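\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rk}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\newcommand{\BA}{\mathbb A}
\newcommand{\BC}{\mathbb C}
\newcommand{\BQ}{\mathbb Q}
\newcommand{\BR}{\mathbb R}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\CC}{\mathcal C}
\newcommand{\CD}{\mathcal D}
\newcommand{\CE}{\mathcal E}
\newcommand{\CF}{\mathcal F}
\newcommand{\CG}{\mathcal G}
\newcommand{\CL}{\mathcal L}
\newcommand{\CO}{\mathcal O}
\newcommand{\CP}{\mathcal P}
\newcommand{\fL}{\mathfrak L}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\Rk}{\mathrm k}
\newcommand{\RK}{\mathrm K}
\newcommand{\RH}{\mathrm H}
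\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\Det}{\mathrm{Det}}
\newcommand{\Rep}{\mathrm{Rep}}
\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\aug}{\mathrm{aug}}
\newcommand{\val}{\mathrm{val}}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\tr}{tr}
\newcommand{\abs}[1]{\lvert#1\rvert}

\begin{document}

\title[Non-abelian Period Relations]{Non-abelian period relations and non-commutative $p$-adic standard $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Rk$ be any number field containing an imaginary quadratic field. Let $\Pi$ be a cuspidal automorphic representation of $\GL_N(\BA_\Rk)$ that has trivial coefficient system and is square-integrable at two finite places, and let $\psi$ be a Hecke character of CM type whose weight exceeds $N$. No self-duality or ordinarity is imposed on $\Pi$. For all but finitely many split primes $p$, we prove that the non-commutative $p$-adic $L$-function of $\Pi\otimes\psi^{-1}$ exists over every finite Galois $p$-extension of $\Rk$ unramified outside $p$. If $p$ is also non-anomalous, the critical values of all Artin twists through these extensions, divided by a CM period, are the determinants of a single unit in the Iwasawa algebra of the maximal such pro-$p$ extension. This applies to non-CM elliptic curves and their symmetric powers. The proof combines an integral cohomological form of the Godement--Jacquet integral with a theorem on free pro-$p$ groups.
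\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Period relations describe how a critical $L$-value changes under twisting. They go back to G. Shimura (\cite{Sh76}), and D. Blasius (\cite{Bl97}) derived their general shape, for twists by Artin representations, from the conjecture of P. Deligne. For abelian twists of the standard $L$-functions of symplectic type they were proved over arbitrary number fields by D. Jiang, B. Sun and F. Tian (\cite{JST19}, completed with D. Liu in \cite{JLST25}). These are statements of rationality, with periods that are defined by automorphic cohomology.

A much finer statement is expected. According to \cite{CFKSV05} and \cite{FK06}, once the critical values are divided by motivic periods, their twists by all Artin representations of a Galois group $\CG$ should be the determinants of \emph{one} element of $K_1$ of a localized Iwasawa algebra of $\CG$. This element is the non-commutative $p$-adic $L$-function. Its existence encodes the integrality of the twisted values, together with congruences modulo high powers of $p$ between $L$-values over different number fields. The purpose of this paper is to construct it for a class of standard $L$-functions of arbitrary degree.

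Let $\RK\subset\BC$ be an imaginary quadratic field. Let $\Rk$ be an extension of $\RK$ of finite degree $d$, with ring of adeles $\BA=\BA_\infty\times\BA_f$. We consider pairs $(\Pi,\psi)$ subject to three conditions:
\begin{enumerate}
\item $\Pi$ is an irreducible regular algebraic cuspidal automorphic representation of $\GL_N(\BA)$, $N\geq 2$, whose coefficient system is trivial;
\item $\Pi$ is square-integrable at two finite places $v_1\neq v_2$;
\item $\psi$ is a character of $\Rk^\times\backslash\BA^\times$ that equals $\mathrm N_{\Rk/\RK}^{-\kappa}$ on $\BA_\infty^\times$, for an integer $\kappa\geq N$.
\end{enumerate}
Put
\[
\pi:=\Pi\otimes\psi^{-1}\abs{\,\cdot\,}_\BA^{\frac{1-N}{2}}.
\]
Then $s=0$ is a critical place of $L(s,\pi)$, and it is the center when $\kappa=N$. Fix a finite set $S_0$ of finite places that contains the ramified places of $\Pi$ and $\psi$ and at least one place other than $v_1,v_2$.

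All but finitely many primes $p=\fp\bar\fp$ that split in $\RK$ are \emph{good} in the sense of Section \ref{s:periods}. For a good prime, that section fixes an identification $\BC=\BC_p$, a CM period $\Omega$, and additive characters $e_v$ for $v\mid\fp$. Let $W\subset\BC_p$ be the ring of Witt vectors of $\overline{\mathbb F}_p$.

Throughout, $S$ denotes a finite set of finite places containing $S_0$ and the places above $\fp$. For an Artin representation $\rho$ of $\Rk$ that is unramified outside $S$ and whose image is a $p$-group, define
\begin{equation}\label{eq:value}
\CL_S(\rho):=\left(\frac{(2\pi\mathrm i)^{N(N-1)/2}\prod_{j=1}^{N}(\kappa-j)!}{\Omega^{\kappa N}}\right)^{d\cdot\dim\rho}\cdot\frac{L^S(0,\pi\otimes\rho)}{\prod_{v\mid\fp}\gamma(0,\pi_v\otimes\rho_v,e_v)}.
\end{equation}
Here $L^S$ omits the factors at $S$ and at infinity.

Let $\Rk_\infty/\Rk$ be a $\BZ_p$-extension, unramified outside $S$, in which no finite place outside $S$ splits completely. The \emph{$\fp$-ramified $\BZ_p$-extension}, namely the compositum of $\Rk$ with the $\BZ_p$-extension of $\RK$ unramified outside $\fp$, always qualifies. The cyclotomic one qualifies if $S$ contains the places above $p$. Put $\Lambda:=W[[\Gal(\Rk_\infty/\Rk)]]$. We will see that there is a unique $\fL_S(\rho)\in\Lambda[\mu_{p^\infty}]$ whose value at each finite order character $\chi$ of $\Gal(\Rk_\infty/\Rk)$ is $\CL_S(\rho\otimes\chi)$.

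Our main result concerns \emph{liftable} pro-$p$ extensions (Definition \ref{def:lift}). If $p$ is unramified in $\Rk$, every pro-$p$ extension unramified outside $p$ is liftable.

\begin{thm}[Non-commutative $p$-adic $L$-function]\label{thm:main}
Let $p$ be a good prime, and let $\CG$ be the Galois group of a liftable pro-$p$ extension of $\Rk$ unramified outside $S$.
\begin{enumerate}
\item If $\fL_S(1)\notin p\Lambda$, then for every finite quotient $G$ of $\CG$ there is a unit $\fL_G\in\Lambda_{(p)}[G]^\times$ such that
\[
\det\rho(\fL_G)=\fL_S(\rho)\qquad\text{for every representation $\rho$ of $G$.}
\]
\item If $\CL_S(1)$ is a $p$-adic unit, then there is a unit $\fL_\CG\in W[[\CG]]^\times$ such that
\[
\det\rho(\fL_\CG)=\CL_S(\rho)\qquad\text{for every Artin representation $\rho$ of $\CG$.}
\]
\end{enumerate}
\end{thm}

Call $p$ \emph{anomalous} if $L(0,\pi_v)^{-1}$ is not a $p$-adic unit for some $v\mid\bar\fp$.

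\begin{cor}\label{cor:almostall}
Suppose that $\kappa>N$. Take $S=S_0\cup\{v\mid p\}$, let $\Rk_\infty$ be the $\fp$-ramified $\BZ_p$-extension, and let $\CG$ be the Galois group of the maximal pro-$p$ extension of $\Rk$ unramified outside $p$. For all but finitely many primes $p$ split in $\RK$, the conclusion of Theorem \ref{thm:main}(1) holds, and so does that of Theorem \ref{thm:main}(2) unless $p$ is anomalous.
\end{cor}

The next statement needs no liftability. For $\kappa=N$ it is a non-vanishing theorem for central values.

\begin{cor}\label{cor:nonvanishing}
If $p$ is good and $\CL_S(1)$ is a $p$-adic unit, then $L^S(0,\pi\otimes\rho)\neq0$ for every Artin representation $\rho$ that is unramified outside $S$ and whose image is a $p$-group.
\end{cor}

Several remarks follow.

\begin{rk}
Let $E/\BQ$ be an elliptic curve with potentially multiplicative reduction at a prime that splits in $\RK$. By \cite{NT21}, each symmetric power $\mathrm{Sym}^{N-1}E$ gives a representation $\Pi$ over $\RK$ that satisfies (1) and (2). The curve may be supersingular at $p$. For $N=2$, the values \eqref{eq:value} lie in the critical range studied by M. Bertolini, H. Darmon and K. Prasanna (\cite{BDP13}).
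\end{rk}

\begin{rk}
By Theorem \ref{thm:main}(2), two Artin representations of $\CG$ that are congruent modulo an ideal have $L$-values that are congruent modulo that ideal. The element $\fL_\CG$ may also be pushed to any $p$-adic Lie quotient of $\CG$, and evaluated at representations with infinite image.
\end{rk}

\begin{rk}
For the Tate motive over totally real fields, non-commutative $p$-adic $L$-functions were constructed by J. Ritter and A. Weiss (\cite{RW11}) and by M. Kakde (\cite{Ka13}), assuming $\mu=0$. Following a strategy of D. Burns and K. Kato, they describe $K_1$ by congruences between abelian $p$-adic $L$-functions, and they verify these congruences on $q$-expansions. The division tower of a CM elliptic curve is treated in \cite{BV10}. For other motives, parts of the required congruences are proved in \cite{DW08} and \cite{Bo14}, for instance. No congruence is verified directly in this paper. We deduce all of them from the integrality of abelian twists over larger auxiliary fields. These fields are usually not CM, so it is essential to work over arbitrary number fields, as in \cite{JST19}.
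\end{rk}

\begin{rk}
For conjugate self-dual $\Pi$, algebraicity in our critical range goes back to M. Harris (\cite{Ha97}). The coherent class of Section \ref{s:coherent} is a simple case of the Eisenstein--Kronecker class of G. Kings and J. Sprang (\cite{KS25}), who used it to prove the integrality of critical Hecke $L$-values. Its normalization by a trace operator is as in \cite{SV24}. Its Gaussian representative follows N. Bergeron, P. Charollois and L. Garc\'ia (\cite{BCG20}, \cite{BCG23}). D. Liu (\cite{Li26}) has recently applied Eisenstein--Kronecker classes to abelian $p$-adic $L$-functions for $\GL_n\times\GL_n$. We apply them to a lattice in a division algebra. The $L$-value then becomes an eigenvalue, and no automorphic period occurs.
\end{rk}

\begin{rk}
Theorem \ref{thm:main} falls short of the general conjecture in two ways, beyond conditions (1)--(3). First, it does not treat arbitrary tame ramification, because such extensions need not be liftable. Second, it does not treat the critical range of \cite{JST19}, in which the twisting character has finite order. Theorem \ref{thm:group} would apply there too, but we cannot prove the analogue of Theorem \ref{thm:abelian}, which requires an integral comparison of Shalika periods under base change.
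\end{rk}

We use the zeta integral of R. Godement and H. Jacquet (\cite{GJ72}) in place of the Friedberg--Jacquet integral, which is why no Shalika model is needed. Section \ref{s:prelim} collects the notions used above. Section \ref{s:two} states the two results on which the proof rests, one automorphic and one group-theoretic. Theorem \ref{thm:main} and its corollaries are deduced from them in Section \ref{s:main}. The two results are proved in Sections \ref{s:abelian} and \ref{s:group}.

\section{Preliminaries}\label{s:prelim}

\subsection{Good primes and CM periods}\label{s:periods}
For a finite place $v\notin S_0$, with uniformizer $\varpi_v$ and residue field of order $q_v$, let $t_{v,0}=1,t_{v,1},\dots,t_{v,N}$ be the eigenvalues of the standard Hecke operators on $\Pi_v$. They are algebraic integers, because $\Pi$ occurs in cohomology with trivial coefficients. We have $L(s,\pi_v)=P_v(q_v^{-s})^{-1}$, where
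\begin{equation}\label{eq:euler}
P_v(X):=\sum_{i=0}^N(-1)^iq_v^{i(i-1)/2}\,t_{v,i}\,\psi(\varpi_v)^{-i}X^i.
\end{equation}
Let $\omega_\Pi$ be the central character of $\Pi$, which has finite order. The $t_{v,i}$, together with the values of $\omega_\Pi$ and $\psi$ on $\BA_f^\times$, generate a number field $\BQ(\Pi,\psi)$ (\cite[Theorem 3.13]{Cl90}).

\begin{defn}
An odd prime $p$ is \emph{good} if it splits in $\RK$, is unramified in $\BQ(\Pi,\psi)$, and is prime to $N$ and to the places in $S_0$.
\end{defn}

Fix a good prime and a field isomorphism $\BC=\BC_p$. Let $\val$ be the valuation with $\val(p)=1$, and let $\fp$ be the prime of $\RK$ that it induces. Then $\BQ(\Pi,\psi)\subset W[\frac1p]$. Condition (3) gives
\begin{equation}\label{eq:valpsi}
\val(\psi(\varpi_v))=\kappa\cdot\val(q_v)\ \text{ if }v\mid\fp,\qquad \val(\psi(\varpi_v))=0\ \text{ if }v\nmid\fp .
\end{equation}
In particular $P_v\in W[X]$ for $v\notin S$.

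The elliptic curve $\BC/\CO_\RK$ has a model $\CE$ over $W$ with an action of $\CO_\RK$, namely the canonical lift of its ordinary reduction. Fix an isomorphism of its formal group with $\widehat{\mathbb G}_m$. We define $\Omega\in\BC^\times$ by writing the pull-back of $dq/q$ as $\Omega\,dz$. If $\Omega_\infty dz$ is a nonzero differential on a fixed model over a number field, then $\Omega=\Omega_\infty/\Omega_p$. Here $\Omega_p$ is the usual $p$-adic period, which is a unit for all but finitely many $p$.

The chosen isomorphism identifies $\CE[\fp^\infty](\BC)=\BQ_p/\BZ_p$ with $\mu_{p^\infty}$. It therefore defines a character $e$ of $\BQ_p$ with kernel $\BZ_p$. For $v\mid\fp$ we put $e_v:=e\circ\mathrm{Tr}_{\Rk_v/\BQ_p}$. All $\gamma$-factors are taken with self-dual measures.

\subsection{Artin twists}
The local factors of $\pi\otimes\rho$ are defined by the local Langlands correspondence. Uniformizers correspond to geometric Frobenius elements $\Fr_v$.

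Let $F$ be a subfield of a finite Galois $p$-extension of $\Rk$, with $F\supset\Rk$. It is reached from $\Rk$ by cyclic steps of degree $p$, so the base change $\Pi_F$ exists (\cite[Chapter 3]{AC89}). Since $p\nmid N$, each step preserves cuspidality and local square-integrability. Hence $(\Pi_F,\psi\circ\mathrm N_{F/\Rk})$ satisfies conditions (1)--(3), and $p$ is good for this pair and the set of places above $S_0$. Write $\CL_{F,S}$ for the corresponding values \eqref{eq:value}. The inductivity of local factors gives
\begin{equation}\label{eq:ind}
\CL_S(\Ind_F^\Rk\chi)=\lambda_F\cdot\CL_{F,S}(\chi),
\end{equation}
where $\lambda_F$ is a product of Langlands constants. It is a fourth root of unity that does not depend on $\chi$, so it lies in $W^\times$.

Irreducible representations of $p$-groups are monomial. Thus $L^S(s,\pi\otimes\rho)$ is entire. The factors $\gamma(s,\pi_v\otimes\rho_v,e_v)^{-1}$ are holomorphic at $s=0$, because the $L$-factor of a unitary generic representation has no pole in $\mathrm{Re}(s)\geq\frac12$. So \eqref{eq:value} is well defined.

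\subsection{Liftable extensions}

\begin{defn}\label{def:lift}
A pro-$p$ extension of $\Rk$ with Galois group $\CG$ is \emph{liftable} if, for every finite quotient $G$ of $\CG$ and every surjection $\widetilde G\to G$ of finite $p$-groups, the map $\Gal(\overline\Rk/\Rk)\to G$ lifts to a continuous homomorphism into $\widetilde G$.
\end{defn}

The lift need not be surjective, and it may ramify anywhere. Every Galois subextension of a free pro-$p$ extension is liftable. For example, this applies to $\RK(\mu_{p^\infty},p^{1/p^\infty})$ over $\RK(\mu_p)$ when $p$ is a regular prime.

\begin{lemma}\label{lem:lift}
If $\mu_p\not\subset\Rk_v$ for all $v\mid p$, then every pro-$p$ extension of $\Rk$ unramified outside $p$ is liftable.
\end{lemma}

\begin{proof}
Write $G=\Gal(L/\Rk)$. For $v\mid p$, the maximal pro-$p$ quotient of the absolute Galois group of $\Rk_v$ is free (\cite[Theorem 7.5.11]{NSW}). For $v\nmid p$, the local map to $G$ factors through $\widehat\BZ$. So the lifting problem is solvable at every place. Moreover $\mu_p\not\subset L$. By Neukirch's theorem (\cite[Theorem 9.5.5]{NSW}), an everywhere locally solvable embedding problem, whose kernel is solvable of order prime to the number of roots of unity in $L$, has a global solution.
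\end{proof}

\subsection{Determinants and the group logarithm}\label{s:log}
Let $\widehat\Lambda$ be the $p$-adic completion of $\Lambda_{(p)}$, and let $R$ be $\Lambda$ or $\widehat\Lambda$. This is a $p$-adically complete local domain in which $p$ is prime. It has a Frobenius lift $\phi$, which extends that of $W$ and raises group elements to the $p$-th power.

Let $G$ be a finite $p$-group. Write $\Rep(G)$ for its representation ring and $\Cl(G)$ for its set of conjugacy classes. A unit $a\in R[G]^\times$ defines a homomorphism
\[
\Det(a):\Rep(G)\to R[\mu_{p^\infty}]^\times,\qquad\rho\mapsto\det\rho(a).
\]

\begin{defn}
A homomorphism $x:\Rep(G)\to R[\mu_{p^\infty}]^\times$ is \emph{abelian-integral} over $R$ if for every subgroup $U$ of $G$ there is $a_U\in R[U^\ab]^\times$ such that $x(\Ind_U^G\chi)=\chi(a_U)$ for all characters $\chi$ of $U^\ab$. It is \emph{normalized} if $a_G=1$.
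\end{defn}

The norm maps from $K_1(R[G])$ to $K_1(R[U])$ show that $\Det(a)$ is abelian-integral. Dividing by the determinant of a lift of $a_G$ makes any abelian-integral $x$ normalized. By Mackey's formula, if $x$ is abelian-integral and $G\to G'$ is a homomorphism of finite $p$-groups, then the composition of $x$ with $\Rep(G')\to\Rep(G)$ is abelian-integral.

Let $\aug$ denote the augmentation. If $U$ has index $p$ in a subgroup $U'$, then $\Ind_U^{U'}1$ is the sum of the characters $\eta$ of $U'/U$. Hence
\begin{equation}\label{eq:aug}
\aug(a_U)=\prod_\eta\eta(a_{U'})\equiv\aug(a_{U'})^p\pmod p .
\end{equation}
Suppose that $x$ is normalized. Then $\aug(a_U)\equiv1\pmod p$ for all $U$, so $\log a_U$ and $\log x(\rho)$ converge. The homomorphism $x$ is equivariant under $\Gal(\BQ_p(\mu_{p^\infty})/\BQ_p)$, since this is true on monomial representations. So there is a unique element $y(x)\in R[\frac1p][\Cl(G)]$ such that $\tr\rho(y(x))=\log x(\rho)$ for all $\rho$. Put
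\[
z(x):=y(x)-\tfrac1p\Psi(y(x)),\qquad\text{where}\quad\Psi\Big(\sum c_g\,g\Big):=\sum\phi(c_g)\,g^p .
\]

If $z(x)=0$, then $y(x)=p^{-m}\Psi^m(y(x))$ for all $m$. This vanishes for large $m$, because $y(x)$ has augmentation zero. Therefore
\begin{equation}\label{eq:torsion}
z(x)=0\quad\Longrightarrow\quad x\text{ takes values in }\mu_{p^\infty}.
\end{equation}

The following theorem is due to R. Oliver and M. Taylor for unramified extensions of $\BZ_p$ (see \cite[Chapter 6]{Ol88}). For rings such as $R$ it is proved in \cite[Section 3]{CPT11}.

\begin{prop}\label{prop:log}
Let $I$ be the kernel of $R[G]\to R[G^\ab]$. Then $z$ maps $\Det(1+I)$ bijectively onto the kernel of $R[\Cl(G)]\to R[G^\ab]$.
\end{prop}

\section{Two Integrality Theorems}\label{s:two}

The first theorem concerns abelian twists. Its point is that no undetermined constant appears, whatever the field $\Rk$ and its ramification at $p$.

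\begin{thm}[Abelian Integrality]\label{thm:abelian}
Let $p$ be a good prime, and let $\CC$ be the Galois group of a finite abelian $p$-extension of $\Rk$ unramified outside $S$. There is an element $a\in W[\CC]$ such that $\chi(a)=\CL_S(\chi)$ for every character $\chi$ of $\CC$.
\end{thm}

On a fixed finite group, an abelian-integral homomorphism need not be a determinant. The congruences of \cite{RW11} and \cite{Ka13} measure the failure. The second theorem says that the failure disappears if the homomorphism extends to a large enough cover.

\begin{thm}[Automatic Congruences]\label{thm:group}
For every finite $p$-group $G$ there is a surjection $\widetilde G\to G$ of finite $p$-groups with the following property. The restriction to $\Rep(G)$ of any homomorphism on $\Rep(\widetilde G)$ that is abelian-integral over $R$ belongs to $\Det(R[G]^\times)$.
\end{thm}

\section{Proof of Theorem \ref{thm:main}}\label{s:main}

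\subsection{Abelian $p$-adic $L$-functions}
Let $G$ be the Galois group of a finite Galois $p$-extension of $\Rk$ unramified outside $S$. Let $U$ be a subgroup, with fixed field $F$. Apply Theorem \ref{thm:abelian} over $F$ to the images of $\Gal(\overline\Rk/F)$ in the finite quotients of $U^\ab\times\Gal(\Rk_\infty/\Rk)$. By \eqref{eq:ind} and passage to the limit, we obtain $a_U\in\Lambda[U^\ab]$ whose value at a pair of finite order characters $(\chi,\chi')$ is $\CL_S((\Ind_U^G\chi)\otimes\chi')$. This proves the existence of $\fL_S(\rho)$, with
\[
\fL_S(\Ind_U^G\chi)=\chi(a_U).
\]
Uniqueness follows from the Weierstrass preparation theorem.

The computation \eqref{eq:aug} gives $\aug(a_U)\equiv\fL_S(1)^{[G:U]}\pmod p$. An element of the local ring $R[U^\ab]$ is a unit if its augmentation is a unit. We conclude the following.

\begin{lemma}\label{lem:ai}
If $\fL_S(1)\notin p\Lambda$, then $\fL_S$ is abelian-integral over $\widehat\Lambda$ on $\Rep(G)$. If $\CL_S(1)$ is a unit, then $\fL_S$ is abelian-integral over $\Lambda$.
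\end{lemma}

In the second case every $\CL_S(\rho)$ is a unit, which proves Corollary \ref{cor:nonvanishing}.

For $v\notin S$, regard $\Fr_v$ as an element of $G\times\Gal(\Rk_\infty/\Rk)$. On $\Rep(G)$ we have
\begin{equation}\label{eq:enlarge}
\fL_{S\cup\{v\}}=\fL_S\cdot\Det(P_v(\Fr_v)),\qquad P_v(\Fr_v)\in\Lambda_{(p)}[G]^\times .
\end{equation}
To see that $P_v(\Fr_v)$ is a unit, note that $P_v$ is nonzero modulo $p$. Moreover $\Fr_v$ has infinite order in $\Gal(\Rk_\infty/\Rk)$, so its powers are linearly independent in $\Lambda/p\Lambda$.

\subsection{Proof of the first assertion}
Take $\widetilde G\to G$ as in Theorem \ref{thm:group}, and a lift $\Gal(\overline\Rk/\Rk)\to\widetilde G$. Choose $S'\supset S$ outside which the lift is unramified. By \eqref{eq:enlarge} we still have $\fL_{S'}(1)\notin p\Lambda$. By Lemma \ref{lem:ai}, $\fL_{S'}$ is abelian-integral over $\widehat\Lambda$ on the image of the lift, and hence on $\widetilde G$. Theorem \ref{thm:group} and \eqref{eq:enlarge} now give
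\begin{equation}\label{eq:completed}
\fL_S|_{\Rep(G)}=\Det(\hat a)\qquad\text{for some }\hat a\in\widehat\Lambda[G]^\times .
\end{equation}

It remains to remove the completion. Finite extensions of $W[\frac1p]$ have trivial Brauer group. So a maximal order containing $W[G]$ has the form $\mathfrak M=\prod_i\mathrm{Mat}_{n_i}(W_i)$. Its factors correspond to representatives $\rho_i$ of the Galois orbits of irreducible representations. Choose $m$ with $p^{m-1}\mathfrak M\subset W[G]$, and choose $a\in\Lambda_{(p)}[G]$ with $a\equiv\hat a\pmod{p^m}$. Then
\[
x_i:=\fL_S(\rho_i)/\det\rho_i(a)\ \in\ 1+p^m(\Lambda_{(p)}\otimes_WW_i).
\]
The element $b:=(\mathrm{diag}(x_i,1,\dots,1))_i$ therefore lies in $1+p\Lambda_{(p)}[G]$. The unit $\fL_G:=ab$ has the required determinant.

\subsection{Proof of the second assertion}
We use the $\fp$-ramified $\BZ_p$-extension. Let $G$ be a finite quotient of $\CG$. By Lemma \ref{lem:ai}, we may divide $\fL_S$ by an element of $\Det(\Lambda[G]^\times)$ to obtain a normalized $x$ that is abelian-integral over $\Lambda$. By \eqref{eq:completed}, $x$ lies in $\Det(1+I)$ for the ring $\widehat\Lambda$. Hence the coefficients of $z(x)$ lie in $\widehat\Lambda\cap\Lambda[\frac1p]=\Lambda$.

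The surjectivity in Proposition \ref{prop:log}, over $\Lambda$, gives $a\in 1+I\subset\Lambda[G]^\times$ with $z(\Det(a))=z(x)$. The injectivity, over $\widehat\Lambda$, gives $x=\Det(a)$. We now specialize along the augmentation $\Lambda\to W$. This shows that the set
\[
X_G:=\{a\in W[G]^\times\mid\det\rho(a)=\CL_S(\rho)\text{ for all }\rho\}
\]
is not empty.

We have $SK_1(W[G])=0$ by \cite{IV12}, and $W[G]$ is a local ring. So $X_G$ is a coset of the commutator subgroup of $W[G]^\times$. For a surjection $G'\to G$, the map on commutator subgroups is surjective, and therefore so is $X_{G'}\to X_G$. As $\CG$ has countably many finite quotients, $\varprojlim X_G$ is not empty. Any element of it serves as $\fL_\CG$. This proves Theorem \ref{thm:main}.

\subsection{Proof of Corollary \ref{cor:almostall}}
Let $p$ be good and unramified in $\Rk$. By Lemma \ref{lem:lift}, the extension in question is liftable. Put $S_1:=S_0\cup\{v\mid\fp\}$. Then
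\[
\CL_{S_1}(1)=\Omega_p^{\kappa Nd}\cdot\ell\cdot\prod_{v\mid\fp}L(1,\pi_v^\vee)^{-1},
\]
where the complex number $\ell$ is a nonzero multiple of $L^{S_0}(0,\pi)$ that does not depend on $p$. Since $\kappa>N$, this is a value of a unitary cuspidal $L$-function at a point with real part at least $1$. So $\ell\neq0$ (\cite{JS76}).

For $v\mid\fp$ we have
\[
L(1,\pi_v^\vee)^{-1}=\prod_{i=1}^N\big(1-\beta_i\,\psi(\varpi_v)\,q_v^{-N}\big),
\]
where the $\beta_i$ are the roots of the Hecke polynomial of $\Pi_v^\vee$ and so are algebraic integers. By \eqref{eq:valpsi}, this factor is an algebraic number and a $p$-adic unit.

By Theorem \ref{thm:abelian}, $\CL_{S_1}(1)$ is integral for every isomorphism $\BC\cong\BC_p$ with a given restriction to $\overline\BQ$. A transcendental number has arbitrarily large images under such isomorphisms, so $\ell$ is algebraic. Hence $\CL_{S_1}(1)$ is a unit for all but finitely many split $p$. For these primes, \eqref{eq:enlarge} shows that $\fL_S(1)\notin p\Lambda$. Moreover $\CL_S(1)=\CL_{S_1}(1)\prod_{v\mid\bar\fp}P_v(1)$ is a unit unless $p$ is anomalous. The corollary now follows from Theorem \ref{thm:main}.

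\section{Proof of Theorem \ref{thm:abelian}}\label{s:abelian}

We realize $\CL_S(\chi)$ as an eigenvalue of an operator on the cohomology of a compact manifold, and then show that the kernel of this operator is an integral class.

\subsection{The manifold}
Let $D$ be the central division algebra over $\Rk$ with invariants $\frac1N$ at $v_1$, $-\frac1N$ at $v_2$, and $0$ elsewhere. Put $D_f:=D\otimes_\Rk\BA_f$. Let $\CO$ be a maximal order of $D$. We identify $\CO_v$ with a matrix ring for $v\neq v_1,v_2$. By condition (2), $\Pi$ is the Jacquet--Langlands transfer of an automorphic representation $\Pi'$ of $D^\times$. The latter is determined by almost all of its local components (\cite{Ba08}).

Choose $\fq\in S_0\setminus\{v_1,v_2\}$ and a unipotent element $u\neq1$ of $\CO_\fq^\times$. It acts non-trivially on $\Pi_\fq$, which is infinite dimensional. For an integer $n\geq1$, define $J=\prod J_v\subset D_f^\times$ by
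\[
J_v:=\CO_v^\times\ \ (v\notin S),\qquad J_v:=1+\varpi_v^n\CO_v\ \ (v\in S,\ v\nmid\fp),\qquad J_v:=1+p^n\CO_v\ \ (v\mid\fp).
\]
We take $n$ so large that the following hold: $\Nrd(J)$ is killed by $\psi$ and by the Artin map to $\CC$; the groups $D^\times\cap gJg^{-1}$ are torsion free; and $u$ acts non-trivially on $(\Pi'_f)^J$.

Put $V:=D\otimes_\RK\BC=\mathrm{Mat}_N(\BC)^d$, a complex vector space of dimension $r:=dN^2$. For $w,z\in V$ write
\[
\nu(z):=\prod_{\tau=1}^d\det z_\tau,\qquad\langle w,z\rangle:=\sum_{\tau=1}^d\tr(w_\tau z_\tau).
\]
Let $dz$ be the wedge product of the differentials of the matrix entries. Let $\CP\subset V$ be the cone of positive definite Hermitian elements, on which $V^\times$ acts by $h\mapsto\gamma h\gamma^*$. Define
\[
\widetilde Y:=D^\times\backslash(\CP\times D_f^\times/J),\qquad Y:=\widetilde Y/\BR_+^\times .
\]
Since $D$ is a division algebra, $Y$ is a closed oriented manifold of dimension $r-1$. The function $\abs{(h,g)}:=\nu(h)\abs{\Nrd g}_\BA$ identifies $\widetilde Y$ with $Y\times\BR_+^\times$.

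By Matsushima's formula, there is a degree $i$ in which the joint eigenspace $H_\Pi\subset\RH^i(Y,\BC)$ of the Hecke operators outside $S$, for the eigenvalues of $\Pi$, is nonzero. It is a sum of copies of $(\Pi_f')^J$, and it is defined over $W[\frac1p]$.

\subsection{The Godement--Jacquet kernel}
Choose $\delta\in\Rk^\times$ that generates the different of $\Rk_v/\BQ_p$ for all $v\mid\fp$. Put $e_v':=e_v(\delta^{-1}\,\cdot\,)$, which is an unramified character. Define a Schwartz function $\Phi=\otimes\Phi_v$ on $D_f$ by
\[
\Phi_v:=\begin{cases}
1_{\CO_v},&v\notin S;\\
1_{J_v},&v\in S,\ v\nmid\fp,\ v\neq\fq;\\
1_{J_\fq}-1_{uJ_\fq},&v=\fq;\\
b\mapsto\int_{J_v}e_v'(-\tr(yb))\,dy,&v\mid\fp .
\end{cases}
\]
Here $dy$ is the additive measure that gives $\CO_v$ volume $1$. The function $\Phi$ is bi-invariant under $J$. Because of its factor at $\fq$, it satisfies $\Phi(0)=0$ and $\int\Phi=0$. With $\CO_\fp:=\prod_{v\mid\fp}\CO_v$, its component above $\fp$ is
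\begin{equation}\label{eq:Phip}
\Phi_\fp(b)=p^{-nr}\,e(-\langle\delta^{-1},b\rangle)\,1_{p^{-n}\CO_\fp}(b).
\end{equation}

On $V\times\CP\times\CP$, with coordinates $(z,h_1,h_2)$, consider the $V$-valued function $w:=h_2z^*h_1^{-1}$. Then $\langle w,z\rangle$ is a positive definite Hermitian form in $z$. Define $r$-forms
\[
\varphi_0:=e^{-\langle w,z\rangle}\,dw,\qquad\varphi:=\nu(w)^{\kappa-N}\varphi_0 .
\]
A pair $(\gamma_1,\gamma_2)\in V^\times\times V^\times$ acts by $z\mapsto\gamma_1z\gamma_2^{-1}$ and $h_j\mapsto\gamma_jh_j\gamma_j^*$, and so it sends $w$ to $\gamma_2w\gamma_1^{-1}$. Thus it fixes $\varphi_0\wedge dz$ and multiplies $\varphi$ by $\nu(\gamma_1^{-1}\gamma_2)^\kappa$. For $\gamma\in D^\times$, the finite part of $\psi$ takes the value $\nu(\gamma)^\kappa$ at $\Nrd\gamma$. Hence
\[
\theta:=\psi(\Nrd(g_1^{-1}g_2))^{-1}\sum_{\xi\in D}\Phi(g_1^{-1}\xi g_2)\,\varphi|_{z=\xi}
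\]
is an $r$-form on $\widetilde Y\times\widetilde Y$. We denote the points of this product by $(y_1,y_2)$, with $y_j=(h_j,g_j)$.

Only invertible $\xi$ contribute to the sum, and for these $\nu(w)=\overline{\nu(\xi)}\,\nu(h_2)/\nu(h_1)$. So each term of $\theta\cdot(\abs{y_2}/\abs{y_1})^s$ is locally the pull-back under $w$ of a holomorphic form of top degree. In particular this form is closed for every $s\in\BC$.

The form $\theta$ and its derivatives decay rapidly as $\abs{y_2}/\abs{y_1}\to\infty$, because $\Phi(0)=0$. They also decay rapidly as $\abs{y_2}/\abs{y_1}\to0$, by Poisson summation, because $\int\Phi=0$. For a character $\chi$ of $\CC$, we therefore obtain an entire family of endomorphisms of $\RH^i(Y,\BC)=\RH^i(\widetilde Y,\BC)$, defined on closed forms $\omega$ on $Y$ by
\[
\Theta_\chi(s)\,\omega:=\int_{y_2\in\widetilde Y}\chi(\Nrd(g_1^{-1}g_2))\left(\frac{\abs{y_2}}{\abs{y_1}}\right)^{s}\theta(y_1,y_2)\wedge\omega(y_2).
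\]
Put $\Gamma_N(s):=(2\pi\mathrm i)^{N(N-1)/2}\prod_{j=0}^{N-1}\Gamma(s-j)$.

\begin{prop}\label{prop:eigen}
Up to a sign that is independent of $\chi$ and $s$, the operator $\Theta_\chi(s)$ acts on $H_\Pi$ by
\[
\Gamma_N(\kappa+s)^d\cdot\frac{L^S(s,\pi\otimes\chi)}{\prod_{v\mid\fp}\gamma(s,\pi_v\otimes\chi_v,e_v')}\cdot(1-u).
\]
\end{prop}

\begin{proof}
By analytic continuation we may assume that $\mathrm{Re}(s)$ is large. Let $\sigma_s$ be the restriction of $\nu(w)^s\varphi$ to $z=1$, where $w=h_2h_1^{-1}$. It is a closed $r$-form on $\CP\times\CP$, invariant under the diagonal action of $V^\times$. Unfolding the sum over $\xi\in D^\times$ shows that $\Theta_\chi(s)$ is the composition of the convergent Hecke series
\begin{equation}\label{eq:series}
\sum_{g\in D_f^\times/J}\Phi(g)\,(\chi\psi^{-1}\abs{\,\cdot\,}_\BA^s)(\Nrd g)\cdot g
\end{equation}
with the operator $T$ given by $(T\omega)(h_1,g):=\int_{h_2\in\CP}\sigma_s(h_1,h_2)\wedge\omega(h_2,g)$.

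We first show that $T$ is a scalar on cohomology. Give $\CP$ its invariant metric, which is complete and has non-positive curvature. At $h_1=1$, the form $\sigma_s$ and its derivatives are bounded by polynomials in $h_2$ times $\nu(h_2)^{\mathrm{Re}(s)}e^{-\langle h_2,1\rangle}$. So for large $\mathrm{Re}(s)$ they decay faster than any prescribed exponential of the distance from $h_1$ to $h_2$.

The geodesic homotopy between the two projections $\mathrm{pr}_1,\mathrm{pr}_2:\CP\times\CP\to\CP$ is equivariant. It gives $\mathrm{pr}_2^*\omega-\mathrm{pr}_1^*\omega=d\eta$, where $\eta$ is a $D^\times$-invariant form that grows, with its derivatives, at most exponentially in that distance. By Stokes' theorem, $T\omega$ is cohomologous to $\pm\omega$ times
\[
\int_{h_2\in\CP}\sigma_s(1,h_2)=\int_\CP\nu(w)^{\kappa+s-N}e^{-\langle w,1\rangle}\,dw=\pm\Gamma_N(\kappa+s)^d .
\]
The last equality is the classical gamma integral of the cone of Hermitian matrices.

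The series \eqref{eq:series} acts on $(\Pi_f')^J$ as a product of local zeta integrals. The factor at $v\notin S$ is $L(s,\pi_v\otimes\chi_v)$. The factor at $\fq$ is $1-u$. The factors at the other places of $S$ prime to $\fp$ are $1$. For $v\mid\fp$, the Fourier transform of $\Phi_v$ with respect to $e_v'$ is $1_{J_v}$, whose zeta integral is the identity on $J_v$-fixed vectors. By the local functional equation (\cite[Theorem 3.3]{GJ72}), the factor at $v$ is $\gamma(s,\pi_v\otimes\chi_v,e_v')^{-1}$.
\end{proof}

For a form $\beta$ on a product whose last factor is $\CP$ or $\widetilde Y$, we define a form $\beta^\flat$ of one degree less as follows: pull $\beta$ back under the scaling action of $\BR_+^\times$ on that factor, and integrate over $\BR_+^\times$. The form $\theta^\flat$ is closed and defines a class in $\RH^{r-1}(Y\times Y,\BC)$. Up to sign, $\Theta_1(0)$ is the cup product with this class followed by integration over the second copy of $Y$.

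\subsection{An equivariant coherent class}\label{s:coherent}
Fix a connected component of $\widetilde Y\times\widetilde Y$. By weak approximation it is represented by a pair $(g_1,g_2)$ whose components at $S$ and above $p$ are $1$. The component is $\Delta\backslash\CP^2$, where
\[
\Delta:=(D^\times\cap g_1Jg_1^{-1})\times(D^\times\cap g_2Jg_2^{-1}).
\]
For $(\gamma_1,\gamma_2)\in\Delta$ we have $\nu(\gamma_j)=1$, because $\nu(\gamma_j)$ is a unit of $\CO_\RK$ congruent to $1$ modulo $\fp$.

Let $M\subset D$ be the lattice with $M_v=\varpi_v^n\CO_v$ for $v\in S$ prime to $\fp$, and $M_v=g_{1,v}\CO_vg_{2,v}^{-1}$ for all other $v$. The abelian scheme
\[
A:=\CE\otimes_{\CO_\RK}M
\]
over $W$ has relative dimension $r$. It carries an action of $\Delta$, and $A(\BC)=V/M$.

We define two torsion points in $D/M=\bigoplus_vD_v/M_v$. The point $x$ has component $1$ at each $v\in S$ prime to $\fp$, and the point $t$ has component $1-u$ at $\fq$. Their other components are $0$. The points $0,t,x$ are distinct and fixed by $\Delta$. They are killed by an ideal of $\CO_\RK$ prime to $\fp$, whose kernel is \'etale over $W$. So they extend to pairwise disjoint sections of $A$. Put $Z:=\{0,t\}$ and $A^\circ:=A\setminus Z$.

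Write $\omega_A$ for the canonical sheaf of $A/W$, and $\RH_\Delta^*$ for equivariant cohomology. The local cohomology of $\omega_A$ along $Z$ is concentrated in degree $r$. So there is an exact sequence
\begin{equation}\label{eq:les}
0\to\RH_\Delta^{r-1}(A,\omega_A)\to\RH_\Delta^{r-1}(A^\circ,\omega_A)\xrightarrow{\mathrm{res}}\RH_Z^r(A,\omega_A)^\Delta\to\RH_\Delta^r(A,\omega_A).
\end{equation}
Let $[0],[t]\in\RH_Z^r(A,\omega_A)$ be the fundamental classes of the two sections.

Choose $\alpha\in\bar\fp$ such that $\alpha\equiv1\pmod\fp$ and $\alpha t=t$. Multiplication by $\alpha$ is a finite \'etale endomorphism of $A$. It commutes with $\Delta$, and $\alpha^{-1}(A^\circ)\subset A^\circ$. Restriction followed by the trace defines an endomorphism $\alpha_*$ of \eqref{eq:les} that fixes $[0]$ and $[t]$.

\begin{lemma}\label{lem:class}
There is a unique class $\Xi\in\RH_\Delta^{r-1}(A^\circ,\omega_A)$ with $\alpha_*\Xi=\Xi$ and $\mathrm{res}(\Xi)=[0]-[t]$. Uniqueness also holds in the analytic cohomology of $A^\circ(\BC)$.
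\end{lemma}

\begin{proof}
By Serre duality, $\alpha_*$ acts on $\RH^{r-j}(A,\omega_A)$ by $\bar\alpha^j$. Since $\bar\alpha\in\fp$, the number $\bar\alpha^j-1$ is a unit of $W$ for $j\geq1$. By the Hochschild--Serre spectral sequence, $\alpha_*-1$ is bijective on $\RH_\Delta^{r-1}(A,\omega_A)$. It is also bijective on the kernel of the map $\RH_\Delta^r(A,\omega_A)\to\RH^r(A,\omega_A)=W$.

The image of $[0]-[t]$ lies in this kernel and is fixed by $\alpha_*$, so it vanishes. Hence $[0]-[t]$ has a preimage under $\mathrm{res}$, and exactly one preimage is fixed by $\alpha_*$. The same argument applies over $\BC$ in the analytic topology.
\end{proof}

Let $X\subset A(\BC)$ be a $\Delta$-stable open set. The group $\Delta$ acts freely and properly on the contractible manifold $\CP^2$. So the analytic groups $\RH_\Delta^*(X,\omega_A)$ are computed by the complex of $\Delta$-invariant smooth forms on $X\times\CP^2$ that are divisible by $dz$. Put
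\[
\theta_0(z):=\sum_{\xi\in M}\big(\varphi_0(z+\xi)-\varphi_0(z-t+\xi)\big).
\]

\begin{lemma}\label{lem:compare}
The image of $\Xi$ in analytic cohomology is represented by $\pm\,\theta_0^\flat\wedge dz$.
\end{lemma}

\begin{proof}
The form $\varphi_0\wedge dz$ is pulled back from a holomorphic form of top degree in $(w,z)$, so it is closed. Now replace $h_2$ by $ch_2$, with $c>0$. As $c\to\infty$, the form $\theta_0$ decays rapidly on compact subsets of $A^\circ(\BC)$. As $c\to0$ it decays rapidly on all of $A(\BC)$, by Poisson summation, because the zero frequencies of the two sums cancel. Thus $\theta_0^\flat\wedge dz$ is a closed $\Delta$-invariant form on $A^\circ(\BC)\times\CP^2$.

Pulling $\varphi_0\wedge dz$ back by $z\mapsto\alpha z$ has the same effect as replacing $h_2$ by $\alpha\bar\alpha h_2$. This substitution does not change the integral over $\BR_+^\times$. Since $\alpha t=t$, the form $\theta_0^\flat\wedge dz$ is fixed by $\alpha_*$.

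The residue may be computed at $h_1=h_2=1$. Near $z=0$ the form is the sum of a smooth form and the term $\xi=0$, which equals
\[
\pm\frac{(r-1)!}{\abs z^{2r}}\sum_{j=1}^r(-1)^j\,\bar z_j\bigwedge_{l\neq j}d\bar z_l\wedge dz .
\]
This is $\pm(2\pi\mathrm i)^r$ times the Bochner--Martinelli kernel. Under the Dolbeault isomorphism it corresponds to the \v Cech class $\pm dz/(z_1\cdots z_r)$ (\cite[Section 5.1]{GH78}), whose residue is $\pm[0]$. The smooth part does not contribute, since the residue is computed by integrating against holomorphic functions over arbitrarily small spheres. The same holds at $t$ with the opposite sign. The assertion follows from the uniqueness in Lemma \ref{lem:class}.
\end{proof}

\subsection{Integrality of the kernel}
Choose a basis $\xi_1,\dots,\xi_r$ of the localization of $\CO$ at $\fp$ over the local ring of $\CO_\RK$ at $\fp$. For every component, it is also a basis of the localization of $M$. Let $z_1',\dots,z_r'$ be the corresponding coordinates on $V$, and write $dz=\mathrm j\cdot dz_1'\wedge\cdots\wedge dz_r'$. Put
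\[
m:=\val(\mathrm N_{\Rk/\RK}\delta),\qquad c_0:=\mathrm j\cdot\nu(\delta)^{\kappa-N}\cdot\Omega^{-\kappa Nd}.
\]
The lattice dual to $\CO_\fp$ under $\langle\,,\rangle$ is $\delta^{-1}\CO_\fp$. Hence
\begin{equation}\label{eq:jac}
\mathrm j^2=\pm\det(\langle\xi_l,\xi_{l'}\rangle)\in\RK^\times,\qquad\val(\mathrm j)=\tfrac12N^2m .
\end{equation}

\begin{prop}\label{prop:integral}
The class of $c_0\,\theta^\flat$ lies in the image of $\RH^{r-1}(Y\times Y,W)$.
\end{prop}

\begin{proof}
We work on the component fixed above. The form $\omega_0:=\Omega^r\,dz_1'\wedge\cdots\wedge dz_r'$ is a $\Delta$-invariant generator of $\omega_A$. The operators $\Omega^{-1}\partial/\partial z_l'$ are invariant derivations of $A$ over $W$.

The polynomial $Q(w):=\nu(\delta w)^{\kappa-N}$ has degree $(\kappa-N)Nd$. It has $\fp$-integral coefficients in the coordinates $\langle w,\xi_l\rangle$, because these are coordinates for the lattice $\delta^{-1}\CO_\fp$. Substituting $\Omega^{-1}\partial/\partial z_l'$ for $\langle w,\xi_l\rangle$ in $Q$ gives a $\Delta$-invariant differential operator $\CD$ on $A$ over $W$. The function $w$ is antiholomorphic in $z$, so
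\[
\CD\varphi_0=\pm\,\Omega^{-(\kappa-N)Nd}\,\nu(\delta)^{\kappa-N}\,\varphi .
\]
By Lemma \ref{lem:compare}, the integral class $\Xi':=\CD(\Xi/\omega_0)\in\RH_\Delta^{r-1}(A^\circ,\CO_A)$ has, at a $\Delta$-fixed point $z\in A^\circ(\BC)$, the value
\begin{equation}\label{eq:valueat}
\Xi'(z)=\pm\,c_0\Big[\Big(\sum_{\xi\in z+M}\varphi|_\xi-\sum_{\xi\in z-t+M}\varphi|_\xi\Big)^\flat\Big]\in\RH^{r-1}(\Delta,\BC).
\end{equation}
The sign does not depend on $z$.

Let $B:=A[\fp^n]=\mu_{p^n}\otimes_{\BZ_p}\CO_\fp$. This group scheme is connected, so $x+B$ is a closed subscheme of $A^\circ$. The group $\Delta$ acts trivially on it. The coordinate ring of $B$ is the free $W$-module on the characters of $B$. On $B(\BC)=p^{-n}\CO_\fp/\CO_\fp$ these characters are the maps $b\mapsto e(\langle y,b\rangle)$, for $y\in\delta^{-1}\CO_\fp/p^n\delta^{-1}\CO_\fp$.

Restrict $\Xi'$ to $x+B$, and take the coefficient of the character $y=\delta^{-1}$. This gives a class in $\RH^{r-1}(\Delta,W)$. By Fourier inversion, its complexification is
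\[
p^{-nr}\sum_{b\in B(\BC)}e(-\langle\delta^{-1},b\rangle)\,\Xi'(x+b).
\]
By \eqref{eq:Phip} and \eqref{eq:valueat}, this is the class of $\pm\,c_0\,\psi(\Nrd(g_1^{-1}g_2))\,\theta^\flat$. Finally $\psi(\Nrd(g_1^{-1}g_2))\in W^\times$ by \eqref{eq:valpsi}.
\end{proof}

\subsection{End of the proof}
The image of $\Nrd(g_1^{-1}g_2)$ in $\CC$ is a locally constant function on $Y\times Y$. For $c\in\CC$, let $\Theta_c$ be the part of $c_0\Theta_1(0)$ that comes from the components on which this image is $c$. Then
\[
c_0\Theta_\chi(0)=\sum_{c\in\CC}\chi(c)\,\Theta_c .
\]
By Proposition \ref{prop:integral}, each $\Theta_c$ preserves the image of $\RH^i(Y,W)$. By Proposition \ref{prop:eigen} and Fourier inversion on $\CC$, it acts on $H_\Pi$ as $a_c\cdot(1-u)$ for a scalar $a_c$.

The space $H_\Pi$ and the nonzero operator $1-u$ on it are defined over $W[\frac1p]$. So $a_c\in W[\frac1p]$. The operator $u$ has an eigenvalue $\zeta\neq1$ on $H_\Pi$, whose order is a power of the residue characteristic of $\fq$. Then $1-\zeta$ is a $p$-adic unit, and $a_c(1-\zeta)$ is an eigenvalue of an integral operator. Hence $a_c\in W$.

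It remains to compare the normalizations. Let $\delta_\fp$ be the idele with component $\delta$ above $\fp$ and $1$ elsewhere, so that $\abs{\delta_\fp}_\BA=p^{-m}$. The formula for the change of additive character gives
\[
\prod_{v\mid\fp}\frac{\gamma(0,\pi_v\otimes\chi_v,e_v)}{\gamma(0,\pi_v\otimes\chi_v,e_v')}=(\omega_\Pi\,\psi^{-N}\chi^N)(\delta_\fp)\cdot p^{N^2m/2}.
\]
Therefore
\[
\sum_{c\in\CC}a_c\,\chi(c)=\epsilon\cdot\chi(\delta_\fp)^N\cdot\CL_S(\chi),\qquad
\epsilon:=\pm\,\mathrm j\,p^{N^2m/2}\cdot\nu(\delta)^{\kappa-N}\cdot(\omega_\Pi\psi^{-N})(\delta_\fp).
\]
By \eqref{eq:jac}, the square of $\mathrm j\,p^{N^2m/2}$ is an element of $\RK$ of even valuation. Since $p$ is odd, it follows that $\epsilon\in W[\frac1p]$. By \eqref{eq:valpsi} and \eqref{eq:jac},
\[
\val(\epsilon)=N^2m+(\kappa-N)Nm-\kappa Nm=0 .
\]
So $a:=\epsilon^{-1}\,\delta_\fp^{-N}\sum_ca_c\,c$ lies in $W[\CC]$, where $\delta_\fp$ now stands for its image in $\CC$. It satisfies $\chi(a)=\CL_S(\chi)$ for all $\chi$. This proves Theorem \ref{thm:abelian}.

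\section{Proof of Theorem \ref{thm:group}}\label{s:group}

Write $G$ as a quotient of a finitely generated free pro-$p$ group $\CF$. We prove two families of identities on $\CF$. Each identity involves finitely many open subgroups, so it holds on a finite quotient of $\CF$. A large enough quotient will be the group $\widetilde G$.

\subsection{Open subgroups of a free pro-$p$ group}
An open subgroup $U$ of $\CF$ is free, so $U^\ab$ is torsion free. Write $U^*$ for its Frattini subgroup.

Suppose that $U$ has index $p$ in an open subgroup $U'$, and let $b\in U'\setminus U$. Then $U'$ has a basis $b,u_1,\dots,u_l$ with all $u_j\in U$. By Schreier's theorem, $b^p$ and the conjugates $b^iu_jb^{-i}$ $(0\leq i<p)$ form a basis of $U$. Hence
\begin{equation}\label{eq:schreier}
U^\ab=\BZ_p\cdot b^p\ \oplus\ \bigoplus_{j=1}^l\BZ_p[U'/U]\cdot u_j .
\end{equation}
In particular, the $b$-invariants of $U^\ab$ have a basis formed by $b^p$ and the products $\prod_ib^iu_jb^{-i}$. These elements map to $b^p$ and $u_j^p$ in $(U')^\ab$. Thus
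\begin{equation}\label{eq:invariants}
\text{the $b$-invariants of $U^\ab$ map injectively into the $p$-th powers of $(U')^\ab$.}
\end{equation}

\begin{lemma}\label{lem:roots}
If $U$ is open in $\CF$, $b\in\CF$ and $b^p\in U^*$, then $b\in U$.
\end{lemma}

\begin{proof}
Join $U$ to $\CF$ by a chain of subgroups, each of index $p$ in the next. If $b\notin U$, there is a step $U_1\subset U_2$ of the chain with $b\in U_2\setminus U_1$. Then $b^p$ belongs to a basis of $U_1$. So $b^p\notin U_1^*$, whereas $U^*\subset U_1^*$.
\end{proof}

\subsection{Test functions}
A \emph{test pair} $(U,C)$ consists of an open subgroup $U$ of $\CF$ and a compact open subset $C$ of $U$ with two properties: $C\cdot[U,U]=C$, and every $b\in\CF$ with $b^p\in C$ lies in $U$. Its \emph{test function} is the induced class function
\[
f_{U,C}(g):=\#\{b\in\CF/U\mid b^{-1}gb\in C\}.
\]

\begin{prop}\label{prop:span}
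Every locally constant class function $\CF\to\BZ_p$ is a $\BZ_p$-linear combination of test functions.
\end{prop}

\begin{proof}
Let $\mathcal A$ be the $\BZ_p$-span of the test functions. It contains $1=f_{\CF,\CF}$. It is a ring, because Mackey's formula expresses $f_{U,C}\cdot f_{U',C'}$ as a sum of test functions of the test pairs $(U\cap bU'b^{-1},\,C\cap bC'b^{-1})$.

For $f\in\mathcal A$, the ring $\BZ_p[f]$ is finite over $\BZ_p$. By Hensel's lemma it contains the characteristic functions of the fibers of $f$ modulo $p$. By compactness, it therefore suffices to show that the test functions modulo $p$ separate conjugacy classes. Given $g\neq1$ and an open normal subgroup $\CF_0$, we will construct a test pair with $C\subset g\CF_0$ and $f_{U,C}(g)=1$. This is enough, since non-conjugate elements remain non-conjugate modulo some $\CF_0$.

Write $g=h^{p^k}$, where $h$ is not a $p$-th power. After shrinking $\CF_0$, we may assume that $h$ is not a $p$-th power in $\CF/\CF_0$. Put $U:=\langle h\rangle\CF_0$, so that $[U,U]\subset\CF_0$. Let $C$ be the preimage in $U$ of a small compact open neighborhood of the class of $g$ in $U^\ab$. Then $C\subset g\CF_0$. If $k=0$, the set $C$ contains no $p$-th power. If $k\geq1$, then $C\subset U^*$ and Lemma \ref{lem:roots} applies. In both cases $(U,C)$ is a test pair.

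When $C$ is small enough, $f_{U,C}(g)$ counts the cosets $bU$ with $b^{-1}gb\in g[U,U]$. We must show that this condition forces $b\in U$. Suppose that
\[
b^{-1}h^{p^j}b\in h^{p^j}[U,U]
\]
for some $j\geq1$. This element lies in $U^*$, so $b^{-1}h^{p^{j-1}}b\in U$ by Lemma \ref{lem:roots}. As $U^\ab$ is torsion free, the same relation holds for $j-1$. By descending induction, $b^{-1}hb\in h[U,U]$.

Thus $b$ commutes with $h$ modulo $\CF_0$, normalizes $U$, and fixes the class of $h$ in $U^\ab$. If $b\notin U$, we may replace $b$ by a power so that $U$ has index $p$ in $U':=\langle b\rangle U$. By \eqref{eq:invariants}, $h$ is a $p$-th power in $(U')^\ab$. Since $U'/\CF_0$ is abelian, $h$ is then a $p$-th power modulo $\CF_0$. This contradicts the choice of $\CF_0$.
\end{proof}

\begin{cor}\label{cor:logintegral}
For every finite quotient $G_1$ of $\CF$ there is a finite quotient $\widetilde G$ of $\CF$ above $G_1$ with the following property. If $x$ is a normalized abelian-integral homomorphism on $\Rep(\widetilde G)$, then $z(x|_{\Rep(G_1)})$ has coefficients in $R$.
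\end{cor}

\begin{proof}
By Proposition \ref{prop:span}, the characteristic function of each conjugacy class of $G_1$ is a combination of test functions. Choose $\widetilde G$ so large that all the test pairs involved are pulled back from $\widetilde G$. We regard them as pairs in $\widetilde G$. The element $z(x|_{\Rep(G_1)})$ is the image of $z(x)$. So it suffices to show that $f_{U,C}(z(x))\in R$ for each of these pairs, where $f_{U,C}$ is extended linearly.

For $g\in\widetilde G$, let $\mathrm{res}_U(g)\in\BZ[U^\ab]$ be the sum of the classes of $b^{-1}gb$, over the cosets $bU$ with $b^{-1}gb\in U$. The formula for induced characters gives $\log a_U=\mathrm{res}_U(y(x))$. Hence $f_{U,C}(y(x))$ is the sum of the coefficients of $\log a_U$ on $C$.

By the definition of a test pair, $b^{-1}g^pb\in C$ implies $b^{-1}gb\in U$. Hence $f_{U,C}(\Psi(y(x)))$ is the sum of the coefficients of $\Psi(\log a_U)$ on $C$. It follows that $f_{U,C}(z(x))$ is a sum of coefficients of
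\[
\tfrac1p\log\big(a_U^p/\Psi(a_U)\big).
\]
In the commutative ring $R[U^\ab]$ we have $a_U^p\equiv\Psi(a_U)\pmod p$. So these coefficients lie in $R$.
\end{proof}

\subsection{Roots of unity}

\begin{prop}\label{prop:torsion}
There is a finite quotient $G_1$ of $\CF$ above $G$ such that every normalized abelian-integral homomorphism $x:\Rep(G_1)\to\mu_{p^\infty}$ is trivial on $\Rep(G)$.
\end{prop}

\begin{proof}
We first observe, for any $G_1$ and any such $x$, that $a_U$ is an element of the group $U^\ab$. Indeed, by Fourier inversion its coefficients lie in $\BZ[\frac1p][\mu_{p^\infty}]\cap R=\BZ$. By Parseval's identity their squares add up to $1$. So $\pm a_U\in U^\ab$, and the sign is $+$ because $p$ is odd. Thus $\chi\mapsto x(\Ind_U\chi)$ is multiplicative in $\chi$.

Now let $\chi$ be a finite order character of an open subgroup $U\neq\CF$. Choose $U'$ and $b$ as in \eqref{eq:schreier}. By \eqref{eq:invariants}, there is a finite order character $\chi'$ of $U'$ that agrees with $\chi$ on the $b$-invariants of $U^\ab$. Then $\chi/\chi'$ factors through the map $b-1$ on $U^\ab$. Hence
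\[
\chi=\chi'|_U\cdot\beta^b\cdot\beta^{-1}
\]
for a finite order character $\beta$ of $U$, where $\beta^b$ is its conjugate under $b$.

Suppose that all these data factor through $G_1$. Since $\Ind_U\beta^b\cong\Ind_U\beta$, multiplicativity gives
\[
x(\Ind_U\chi)=x\big(\Ind_U(\chi'|_U)\big)=\prod_{\eta}x\big(\Ind_{U'}(\chi'\eta)\big),
\]
where $\eta$ runs over the characters of $U'/U$. After finitely many such steps we reach characters of $\CF$, on which $x$ is trivial. Apply this procedure to each irreducible representation of $G$, all of which are monomial. Any $G_1$ through which the finitely many resulting data factor has the required property.
\end{proof}

\subsection{End of the proof}
Choose $G_1$ by Proposition \ref{prop:torsion}, and then $\widetilde G$ by Corollary \ref{cor:logintegral}. Let $x$ be abelian-integral on $\Rep(\widetilde G)$. After dividing by a determinant, we may assume that $x$ is normalized. Let $x_1$ be its restriction to $\Rep(G_1)$.

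By Corollary \ref{cor:logintegral}, $z(x_1)$ lies in $R[\Cl(G_1)]$. Its image in $R[G_1^\ab]$ is zero, because $x_1$ is normalized. By Proposition \ref{prop:log}, there is $a\in1+I\subset R[G_1]^\times$ with $z(x_1/\Det(a))=0$. By \eqref{eq:torsion}, the normalized abelian-integral homomorphism $x_1/\Det(a)$ takes values in $\mu_{p^\infty}$. By Proposition \ref{prop:torsion}, it is trivial on $\Rep(G)$. So $x|_{\Rep(G)}$ is the determinant of the image of $a$ in $R[G]^\times$. This proves Theorem \ref{thm:group}.

\end{document}
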